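\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{}
\renewcommand{\thecondition}{A\arabic{condition}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\varepsilon}

\begin{document}

\title[Extremal singular values of matrix branching random walks]
{Phase transitions and non-universal logarithmic corrections for the extremal singular values of matrix branching random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

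\begin{abstract}
We consider a branching random walk on $\mathrm{GL}(d,\R)$ whose steps have a density. We find the second-order asymptotics of the extremum, over generation $n$, of a linear combination of the logarithms of the singular values. With $\beta$ the critical parameter, the correction to the linear term is $\frac{\chi}{\beta}\log n$ in probability, and almost surely its coefficient oscillates between $\frac{\chi-1}{\beta}$ and $\frac{\chi}{\beta}$.

In contrast with the real line, $\chi$ need not be $3/2$: it is given by exit exponents of Brownian motion from explicit cones. For the smallest operator norm there are phase transitions at $\beta=1,3,6,\dots,d(d-1)/2$, and after the first of them $\chi$ varies continuously with the model. For Gaussian matrices and $1<\beta<3$ we obtain $\chi=1+\pi/(\pi-\arctan\beta)$.
\end{abstract}

\subjclass[2020]{Primary 60J80; Secondary 60B15, 60G70, 60J05}
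\keywords{Branching random walks; Products of random matrices; Singular values; Minimal position; Random walks in cones}

\maketitle
\tableofcontents

\section{Introduction}

In a matrix branching random walk, every particle $u$ of a Galton--Watson tree carries a random matrix, and its position $G_u$ is the product of the matrices along its line of descent. A basic question is how large, and how small, $G_u$ can be in generation $n$.

On the real line, the extremal position has a linear term and a logarithmic correction. Measured in units of the inverse critical parameter, the coefficient of the logarithm is $3/2$, whatever the reproduction law, under moment conditions. Grama, Mentemeier and Xiao found the same coefficient for the vector norm $\log\|G_ux\|$ in \cite{GMX22}. In \cite{GMX25} they showed that, for positive matrices, the derivative martingale and the Seneta--Heyde scaling also behave as on the line. These results suggest that non-commutativity makes the proofs harder but leaves the answers unchanged.

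We show that it changes the answer. Suppose, for instance, that each particle has two children and that all matrices are independent $2\times2$ matrices with standard Gaussian entries. Then, in probability,
\[
\min_{|u|=n}\log\|G_u\|=\gamma n+\frac1\beta\Big(1+\frac{\pi}{\pi-\arctan\beta}\Big)\log n+o(\log n),
\]
where $\gamma$ is a constant and $\beta\approx1.33$ is the critical parameter. The bracket is approximately $2.42$.

Our main result, Theorem \ref{thm:main}, treats linear combinations of the logarithms of the singular values, in every dimension, for steps having a density and with arbitrary dependence between siblings. It gives the coefficient of the logarithm in probability, together with its almost sure upper and lower limits. For the smallest norm (Theorem \ref{thm:norm}) there are $d$ phases. In the $k$-th phase, the $k$ largest singular values of the minimizing matrix agree up to a factor $n^{o(1)}$. The value $3/2$ belongs to the first phase only. For $k\ge2$ the coefficient lies strictly between $k^2/2$ and $k^2/2+1$.

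The mechanism can be seen by writing $G_u$ in triangular form. The logarithms of the diagonal entries perform a Markov-dependent branching random walk in $\R^d$. When the branching is strong, the cheapest way to have a small norm is to make the first $k$ diagonal entries equal. The gaps between them then have no drift. Yet they must stay nonnegative along the whole line of descent, for otherwise an off-diagonal entry becomes large. This adds $k-1$ walls to the barrier that produces the $3/2$ on the line. The barrier meets the walls at angles which depend on $\beta$, and the coefficient is computed from the resulting cone.

\textit{Related works and history of the problem.}
The coefficient $3/2$ was found by Bramson \cite{Bra78} for branching Brownian motion, and by Addario-Berry and Reed \cite{AR09} and Hu and Shi \cite{HS09} for branching random walks. The almost sure oscillation is also due to \cite{HS09}, and convergence in law to A\"id\'ekon \cite{Aid13}. Other coefficients occur for the Euclidean norm in $\R^d$ \cite{Mal15} and in time-inhomogeneous models \cite{FZ12}. In a time-dependent random environment the coefficient is not universal \cite{MM19}. In our model the reproduction law is the same for all particles at all times.

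For matrices, the closest work is \cite{GMX22}, which also assumes a density. It states the $3/2$ law for the minimal operator norm as well. That particular statement needs the restriction $\beta<1$; see Remark \ref{rem:GMX}. The change of measure that we use is a version on flags of the one in \cite{BDGM14,GMX22,GMX25}. The large deviation principle for the vector of singular values is due to Sert \cite{Ser19}.

The link between singular values and paths confined to a Weyl chamber is classical. It appears in Bougerol's local limit theorem \cite{Bou81} and in the work of Biane, Bougerol and O'Connell \cite{BBO05}. Random walks in cones with independent increments were treated by Denisov and Wachtel \cite{DW15}. Since our increments are dependent and only exponents are needed, we derive the cone estimates from the invariance principle by a multi-scale argument. The use of truncated first and second moments follows the one-dimensional scheme of A\"id\'ekon and Shi \cite{AS10}.

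\section{Notation and conditions}

\subsection{Basic notation}
For $x,y\in\R^q$ we write $x\cdot y$ for the scalar product and $|x|$ for the maximum norm. For a real number $b$, the inequality $x\ge b$ is meant coordinatewise, and $\one=(1,\dots,1)$. Positive constants $c,C$ may change from line to line.

Let $d\ge2$ and $\mathbb G=\mathrm{GL}(d,\R)$. The Euclidean operator norm is $\|g\|$, and $\kappa(g)\in\R^d$ is the decreasing vector of the logarithms of the singular values of $g$. Thus $|\kappa(g)|=\log\max\{\|g\|,\|g^{-1}\|\}$, and
\begin{equation}\label{eq:lip}
|\kappa(gh)-\kappa(g)|\le|\kappa(h)|,\qquad g,h\in\mathbb G.
\end{equation}
For $x\in\R^d$, $e^x$ is the diagonal matrix with entries $e^{x_i}$. We put
\[
\alpha_i=e_i-e_{i+1}\quad(1\le i<d),\qquad \rho=\Big(\frac{d+1}2-i\Big)_{1\le i\le d},\qquad \mathfrak a^+=\{x_1\ge\dots\ge x_d\}.
\]

Let $\mathbb F$ be the space of complete flags in $\R^d$, with its rotation invariant probability measure $d\xi$. The columns of $K\in\mathrm O(d)$ span a flag $\xi$. Write $gK=K'T$, with $K'$ orthogonal and $T$ upper triangular with positive diagonal. Then $K'$ spans $g\xi$, and
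\[
\sigma(g,\xi)=(\log T_{11},\dots,\log T_{dd})
\]
depends only on $g$ and $\xi$. We have $\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi)$ and $|\sigma(g,\xi)|\le|\kappa(g)|$.

\subsection{The branching random walk}
Each particle $u$ has children whose matrices form an independent copy of a point process on $\mathbb G$ with $N$ points. The ancestor of $u$ in generation $j$ is $u|j$, and the position of a particle of generation $|u|=n$ is $G_u=g_{u|n}\cdots g_{u|1}$. Let $m=\E N$, and let $m\mu$ be the intensity measure of the point process, so that $\mu$ is a probability measure. We write $\mathbf P$ for $\P$ conditioned on survival.

Throughout, $w\in\R^d\setminus\{0\}$ is fixed and
\[
M_n=\min_{|u|=n}w\cdot\kappa(G_u),\qquad \min\emptyset=\infty.
\]
The choices $w=e_i$ and $w=-e_i$ give the minimum and the maximum of the $i$-th singular value. The choice $w=e_1-e_d$ gives the smallest condition number.

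\subsection{Assumptions}

\begin{condition}\label{A1}
We have $m>1$ and $\E N^2<\infty$.
\end{condition}

\begin{condition}\label{A2}
The measure $\mu$ has a Lebesgue density $f\le f_0$, where $f_0$ is bounded, $f_0(KgK')=f_0(g)$ for $K,K'\in\mathrm O(d)$, and $\int e^{\eta|\kappa(g)|}f_0(g)\,dg<\infty$ for some $\eta>0$.
\end{condition}

\begin{condition}\label{A3}
For some $\ell\ge1$ and $g_0\in\mathbb G$, the density of $\mu^{*\ell}$ is bounded below by a positive constant on a neighbourhood of $\mathrm{SO}(d)g_0$.
\end{condition}

The law $\mu$ need not be rotation invariant. Conditions \ref{A2} and \ref{A3} hold, for example, if $f$ is continuous, compactly supported in $\mathbb G$ and positive at a nonzero multiple of the identity. They also hold for Gaussian matrices.

Let $\Theta$ be the interior of the set of $\theta\in\R^d$ such that $\int e^{\theta\cdot\sigma(g,\xi)}f_0(g)\,dg<\infty$. The integral does not depend on $\xi$, and $\Theta$ is a convex neighbourhood of $0$. For $\theta\in\Theta$ define
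\[
P_\theta\varphi(\xi)=\int e^{\theta\cdot\sigma(g,\xi)}\varphi(g\xi)\,\mu(dg).
\]
By Lemma \ref{lem:operator}, $P_\theta$ has a dominant eigenvalue $e^{\Lambda(\theta)}$, with an eigenfunction $h_\theta$ bounded away from $0$ and $\infty$. The function $\Lambda$ is analytic and strictly convex.

For $\beta>0$, let $\lambda$ be the Euclidean projection of $\rho-\beta w$ on the convex cone $\mathfrak a^+$, and let $\theta(\beta)=\lambda-\rho$. By the characterization of the projection on a cone,
\begin{equation}\label{eq:theta}
\theta(\beta)=-\beta w+\sum_{i<d}t_i\alpha_i,\qquad t_i\ge0,\qquad t_i\,(\alpha_i\cdot\lambda)=0.
\end{equation}
We set
\[
J=\{i:t_i>0\}\ \subset\ J'=\{i:\alpha_i\cdot\lambda=0\}.
\]
These objects depend on $\beta$ and $w$ only, and not on $\mu$. The next condition plays the role of the boundary case condition of \cite{GMX22,GMX25}.

\begin{condition}\label{A4}
There is $\beta>0$ such that $\theta=\theta(\beta)$ belongs to $\Theta$,
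\[
\log m+\Lambda(\theta)=\theta\cdot\nabla\Lambda(\theta),
\]
and $w$ is not in the linear span of $\{\alpha_i:i\in J'\}$.
\end{condition}

The last requirement is automatic when $w_1+\dots+w_d\ne0$. By strict convexity, $\theta\cdot\nabla\Lambda(\theta)>\Lambda(\theta)$ for $\theta\neq0$. So, for such $w$, every $\beta$ with $\theta(\beta)\in\Theta$ occurs for some $m>1$. From now on $\beta,\theta,J,J'$ are those of \ref{A4}, and
\[
v=\nabla\Lambda(\theta),\qquad \Sigma=\nabla^2\Lambda(\theta),\qquad \gamma=w\cdot v .
\]
By Lemma \ref{lem:operator},
\begin{equation}\label{eq:drift}
\alpha_i\cdot v=0\quad(i\in J'),\qquad \alpha_i\cdot v>0\quad(i\notin J').
\end{equation}

\subsection{Change of measure and cone exponents}
Given matrices $g_1,g_2,\dots$ and $K_0\in\mathrm O(d)$ spanning a flag $\xi$, let $G_n=g_n\cdots g_1$ and $\xi_n=G_n\xi$. Write
\[
g_jK_{j-1}=K_jT_j,\qquad G_nK_0=K_ne^{S_n}U_n,
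\]
where $T_j$ is triangular as above, $S_n=\sigma(G_n,\xi)$, and $U_n$ is upper triangular with unit diagonal. Put
\[
Y_n=S_n-nv,\qquad V_n=-\theta\cdot Y_n,
\]
\[
Z_n=\big(V_n,(\alpha_i\cdot Y_n)_{i\in J'}\big),\qquad Z_n^\circ=\big(V_n,(\alpha_i\cdot Y_n)_{i\in J}\big).
\]
By \eqref{eq:theta} and \eqref{eq:drift}, we have $\alpha_i\cdot Y_n=\alpha_i\cdot S_n$ for $i\in J'$, and
\begin{equation}\label{eq:V}
\beta(w\cdot S_n-\gamma n)=V_n+\sum_{i\in J}t_i\,\alpha_i\cdot S_n .
\end{equation}
Evaluated along the line of descent of a particle $u$, these quantities are written $S(u)$, $V(u)$, and so on.

Let $\Q_\xi$ be the law under which, given the past, $g_{n+1}$ has distribution
\[
e^{\theta\cdot\sigma(g,\xi_n)-\Lambda(\theta)}\,\frac{h_\theta(g\xi_n)}{h_\theta(\xi_n)}\,\mu(dg).
\]
Conditioning on successive generations and using \ref{A4} gives the many-to-one formula: for measurable $F\ge0$,
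\begin{equation}\label{eq:m21}
\E\sum_{|u|=n}F(g_{u|1},\dots,g_{u|n})=\E_{\Q_\xi}\Big[\frac{h_\theta(\xi)}{h_\theta(\xi_n)}\,e^{V_n}F(g_1,\dots,g_n)\Big].
\end{equation}

Let $B$ be a centred Brownian motion in $\R^d$ with covariance $\Sigma$. For $I\subset J'$, the process $B^I=(-\theta\cdot B,(\alpha_i\cdot B)_{i\in I})$ is a nondegenerate Brownian motion, by the last part of \ref{A4}. Its exit exponent $p(I)\ge1$ from the orthant is defined by
\[
\P\big(\one+B^I_s>0\text{ for all }s\le t\big)\asymp t^{-p(I)/2},\qquad t\to\infty;
\]
see Section \ref{sec:BM}. The constant which replaces $3/2$ is
\begin{equation}\label{eq:chi}
\chi=\frac{p(J')+p(J)+|J|+1}{2}.
\end{equation}
It equals $3/2$ when $J'=\emptyset$, and $\chi\ge 3/2$ always.

\section{Main results}

\subsection{The extremal position in a general direction}

\begin{theorem}\label{thm:main}
Assume conditions \ref{A1}--\ref{A4}. Then
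\[
\lim_{n\to\infty}\frac{M_n-\gamma n}{\log n}=\frac{\chi}{\beta}\qquad\text{in $\mathbf P$-probability},
\]
and, $\mathbf P$-almost surely,
\[
\liminf_{n\to\infty}\frac{M_n-\gamma n}{\log n}=\frac{\chi-1}{\beta},\qquad
\limsup_{n\to\infty}\frac{M_n-\gamma n}{\log n}=\frac{\chi}{\beta}.
\]
Moreover, if $u_n$ is a particle attaining $M_n$, then $\alpha_i\cdot\kappa(G_{u_n})=o(\log n)$ in $\mathbf P$-probability for every $i\in J$.
\end{theorem}

The proof is given in Section \ref{sec:proof}. The theorem says nothing about the terms of order $o(\log n)$. In particular, we do not prove convergence in law, and we do not treat steps without a density.

\subsection{The smallest norm}
For $w=-e_1$, that is, for the largest norm, $J'=\emptyset$ and $\chi=3/2$ for every $\beta$. The smallest norm behaves differently.

Suppose that $\lambda_1=\dots=\lambda_k$ with $k\ge2$. By Lemma \ref{lem:operator}, the matrix $(\Sigma_{ij})_{i,j\le k}$ is then invariant under permutations of the indices. Let $\tau_k^2$ be its eigenvalue on $\R\one$ divided by its eigenvalue on $\one^\perp$. For $b>0$, let $p_k(b)$ be the exit exponent of standard Brownian motion in $\R^k$ from the cone
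\[
\mathcal C_k(b)=\Big\{x:\ x_1>\dots>x_k,\quad \sum_{i=1}^k\Big(\frac bk+\frac{k+1}2-i\Big)x_i>0\Big\}.
\]

\begin{theorem}\label{thm:norm}
Let $w=e_1$, so that $M_n=\min_{|u|=n}\log\|G_u\|$, and assume conditions \ref{A1}--\ref{A4}. Let $k\le d$ be the largest integer with $k(k-1)/2<\beta$. Then $J=\{1,\dots,k-1\}$, and the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\beta<1$, then $\chi=3/2$.
\item If $k\ge2$, and either $k=d$ or $\beta<k(k+1)/2$, then
\[
\chi=\frac k2+p_k(\beta\tau_k)\in\Big(\frac{k^2}2,\frac{k^2}2+1\Big).
\]
For $k=2$ this reads $\chi=1+\dfrac{\pi}{\pi-\arctan(\beta\tau_2)}$.
\item If $k<d$ and $\beta=k(k+1)/2$, then $\chi=\frac12\big(k+p_k(\beta\tau_k)+p_{k+1}(\beta\tau_{k+1})\big)$, where $p_1\equiv1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\theta_i=-\beta/k+i-(k+1)/2$ for $i\le k$, and $\theta_i=0$ for $i>k$. Then $\lambda=\theta+\rho$ has equal first $k$ coordinates. If $k<d$, then $\lambda_k-\lambda_{k+1}=(k+1)/2-\beta/k\ge0$, and the later gaps equal $1$. Also \eqref{eq:theta} holds with $t_i=(k-i)(\beta/k-i/2)>0$ for $i<k$, and $t_i=0$ otherwise. Hence $\theta=\theta(\beta)$ and $J=\{1,\dots,k-1\}$. We have $J'=J\cup\{k\}$ in case (iii), and $J'=J$ otherwise.

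The linear change of variables which makes $(B_1,\dots,B_k)$ standard acts by one scalar on $\R\one$ and by another on $\one^\perp$. It turns the conditions $B^J>0$ into those defining $\mathcal C_k(\beta\tau_k)$. In case (iii) the formula for $\theta$ is also valid with $k+1$ in place of $k$, which identifies $p(J')$. The formulas for $\chi$ follow from \eqref{eq:chi}.

For $k\ge2$, the cone $\mathcal C_k(b)$ lies strictly between $\{x_1>\dots>x_k,\ x\cdot\one>0\}$ and $\{x_1>\dots>x_k\}$. The positive harmonic functions of these two cones are $(x\cdot\one)\prod_{i<j}(x_i-x_j)$ and $\prod_{i<j}(x_i-x_j)$. Strict domain monotonicity of the Dirichlet eigenvalue therefore gives $0<p_k(b)-k(k-1)/2<1$. Finally, $\mathcal C_2(b)$ is a wedge of angle $\pi-\arctan b$, so that $p_2(b)=\pi/(\pi-\arctan b)$.
\end{proof}

\subsection{Products of random matrices in a cone}
The main ingredient of the proof is the following estimate for a single product.

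\begin{theorem}\label{thm:cone}
Assume conditions \ref{A2}--\ref{A4} and let $\ee>0$.
\begin{enumerate}[label=\rm(\roman*)]
\item There is $C$ such that, for all $\xi\in\mathbb F$, $n\ge1$ and $x\ge1$,
\[
\Q_\xi\big(Z_j\ge-x\text{ for all }j\le n,\ |Z_n^\circ|\le x\big)\le Cx^Cn^{-\chi+\ee}.
\]
\item There are $\delta,C>0$ such that $\Q_\xi(E_n(a))\ge n^{-\chi-\ee}$ for all large $n$, all $\xi\in\mathbb F$ and all $0\le a\le n^{1/4}$. Here $E_n(a)$ is the event that, with $j^*=\min\{j,n-j\}$,
\begin{gather}
|Y_j|\le C\sqrt j,\quad |\kappa(g_j)|\le C(1+j^*)^{1/4},\quad Z_j\ge\delta\sqrt{j^*}-C\qquad(1\le j\le n),\label{eq:E1}\\
V_j-a\ge\delta\sqrt{n-j}-C\quad(n/8\le j\le n),\qquad |Z^\circ_n-ae_1|\le C.\label{eq:E2}
\end{gather}
\end{enumerate}
\end{theorem}

Theorem \ref{thm:cone} is proved in Section \ref{sec:cone}.

\subsection{Applications}\ \medskip

\textit{Gaussian matrices.}
Let the entries be independent standard Gaussian variables. The $T_{ii}^2$ are then independent chi-square variables with $d-i+1$ degrees of freedom, so that
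\[
\Lambda(\theta)=\sum_{i=1}^d\Big[\frac{\theta_i}2\log2+\log\Gamma\Big(\frac{d-i+1+\theta_i}2\Big)-\log\Gamma\Big(\frac{d-i+1}2\Big)\Big].
\]
The matrix $\Sigma$ is diagonal, and so $\tau_k=1$. Take $w=e_1$. As $\beta$ runs through $(0,d(d+1)/2)$, the value of $m$ given by \ref{A4} runs through $(1,\infty)$. Thus every supercritical offspring law with finite variance is covered. In every dimension $d\ge2$,
\[
\chi=\frac32\quad(\beta<1),\qquad \chi=\frac53\quad(\beta=1),\qquad \chi=1+\frac{\pi}{\pi-\arctan\beta}\quad(1<\beta<3).
\]
For $d=2$ the transition takes place at $m\approx1.51$. Beyond it, $\beta$ solves
\[
\log m=-\frac\beta2\,\frac{\Gamma'(z)}{\Gamma(z)}-2\log\Gamma(z)+\frac12\log\pi,\qquad z=\frac{3-\beta}4 .
\]
The example of the introduction is the case $m=2$.

\medskip
\textit{Branching Brownian motion on the linear group.}
Let particles split in two at rate $b$ and move according to the Stratonovich equation $dG=dW\circ G$, where $W$ has independent standard Brownian entries. At integer times this is a matrix branching random walk with $\log m=b$ and $\Lambda(\theta)=\frac12\theta\cdot\theta+\theta\cdot\rho$. Conditions \ref{A2} and \ref{A3} follow from the positivity and the Gaussian decay of the heat kernel. For the smallest norm and $1/2<b<5/2$ we find
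\[
\beta=\sqrt{4b-1},\qquad \gamma=\frac{d-2-\beta}2,\qquad \chi=1+\frac{\pi}{\pi-\arctan\sqrt{4b-1}} .
\]

\begin{remark}\label{rem:GMX}
In \cite{GMX22} the minimum is studied under the condition $\log m+\Lambda(-\beta e_1)=0=\partial_1\Lambda(-\beta e_1)$, which is the right one for the vector norm. Suppose that it holds with $\beta>1$ and $-\beta e_1\in\Theta$. By Lemma \ref{lem:operator}, $\alpha_1\cdot\nabla\Lambda(-\beta e_1)<0$. So $\theta'=-\beta e_1+t\alpha_1$ satisfies $\log m+\Lambda(\theta')<0$ for small $t>0$. Since $\|g\|^{-\beta}\le e^{\theta'\cdot\sigma(g,\xi)}$, the mean of $\sum_{|u|=n}\|G_u\|^{-\beta}$ decays exponentially. Hence $\min_{|u|=n}\log\|G_u\|$ grows linearly, and not logarithmically as stated in the arXiv version of \cite{GMX22}. The results of that paper on the vector norm are not affected.
\end{remark}

\section{Auxiliary statements}

\subsection{Transfer operators}

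\begin{lemma}\label{lem:operator}
Assume conditions \ref{A2} and \ref{A3}. For $\theta\in\Theta$, the operator $P_\theta$ on bounded Borel functions has a simple dominant eigenvalue $e^{\Lambda(\theta)}$, a spectral gap, and an eigenfunction $h_\theta$ bounded away from $0$ and $\infty$. The function $\Lambda$ is analytic, with positive definite Hessian. The function $\lambda\mapsto\Lambda(\lambda-\rho)$ is symmetric, and $\alpha_i\cdot\nabla\Lambda(\theta)$ has the same sign (positive, zero or negative) as $\alpha_i\cdot(\theta+\rho)$.
\end{lemma}

\begin{lemma}\label{lem:FCLT}
Assume conditions \ref{A2}--\ref{A4}. For any flags $\xi^{(t)}$, the process $(Y_{\lfloor ts\rfloor}/\sqrt t)_{s\ge0}$ under $\Q_{\xi^{(t)}}$ converges in law to $B$ as $t\to\infty$. Moreover, uniformly in $\xi$ and $j$, and for each $r\ge2$,
\begin{equation}\label{eq:moments}
\E_{\Q_\xi}|Y_j|^r\le C_rj^{r/2},\qquad \Q_\xi(|\kappa(g_j)|>x)\le Ce^{-cx}.
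\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem:operator} and \ref{lem:FCLT}]
Replacing $g$ by $Kg$, with $K$ uniform in $\mathrm{SO}(d)$, preserves Lebesgue measure and $\sigma(g,\xi)$, and makes $g\xi$ uniform. Hence \ref{A2} and \ref{A3} give, for $\varphi\ge0$ and all $\xi$,
\[
c\int\varphi\le P_\theta^\ell\varphi(\xi)\le C\int\varphi .
\]
Birkhoff's contraction theorem \cite{Bir57} yields $\Lambda(\theta)$ and $h_\theta$. The tilted chain $(\xi_n)$ satisfies Doeblin's condition, which gives the spectral gap. As $P_\theta$ is analytic in $\theta$, so is $\Lambda$. Its gradient and Hessian are the asymptotic mean and covariance of $S_n$ under the tilted law; see \cite{HH01}.

By H\"older's inequality, \ref{A2} and the openness of $\Theta$, the variable $|\kappa(g_j)|$ has a uniformly bounded conditional exponential moment under the tilted law. By Doeblin's condition, the Poisson equation has a bounded solution $\psi$, so that $Y_n+\psi(\xi_n)$ is a martingale. Its conditional covariances are bounded functions of the chain, and their averages converge to $\Sigma$ in probability, uniformly in the initial flag. The martingale invariance principle and Burkholder's inequality now give Lemma \ref{lem:FCLT}.

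If $x\cdot\Sigma x=0$, then the martingale increment in the direction $x$ vanishes almost surely in the stationary regime. So $x\cdot\sigma(g,\xi)$ is a function of $\xi$ and $g\xi$. Since $(g\xi,\sigma(g,\xi))$ has a density on $\mathbb F\times\R^d$, this forces $x=0$.

The function $\phi_\theta(g)=\int e^{\theta\cdot\sigma(g,\xi)}d\xi$ is a spherical function. By Harish-Chandra's theorem \cite[Chapter IV, Theorem 4.3]{Hel84}, it is invariant under permutations of the coordinates of $\theta+\rho$. The set $\Theta+\rho$ is therefore symmetric. So is $L(\lambda)=\Lambda(\lambda-\rho)$, because
\[
\Lambda(\theta)=\lim_{n\to\infty}\frac1n\log\int P^n_\theta1(\xi)\,d\xi=\lim_{n\to\infty}\frac1n\log\int\phi_\theta\,d\mu^{*n}.
\]
Let $\lambda'$ be $\lambda$ with the coordinates $i$ and $i+1$ exchanged. Then
\[
(\nabla L(\lambda)-\nabla L(\lambda'))\cdot(\lambda-\lambda')=2\,(\alpha_i\cdot\nabla L(\lambda))\,(\alpha_i\cdot\lambda),
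\]
and the left side is positive if $\lambda\ne\lambda'$. If $\lambda=\lambda'$, symmetry gives $\alpha_i\cdot\nabla L(\lambda)=0$.
\end{proof}

\subsection{The triangular factor}
Write $T_j=A_je^{S_j-S_{j-1}}$, where $A_j$ has unit diagonal and $\|A_j\|\le e^{2|\kappa(g_j)|}$. By induction,
\begin{equation}\label{eq:U}
U_n=\big(e^{-S_n}A_ne^{S_n}\big)\cdots\big(e^{-S_1}A_1e^{S_1}\big),\qquad
(U_n)_{i,i+1}=\sum_{j=1}^n(A_j)_{i,i+1}\,e^{-\alpha_i\cdot S_j}.
\end{equation}
The next three lemmas use this to pass between singular values and diagonal entries.

\begin{lemma}\label{lem:pivot}
There is $C_0$ with the following property. For every $g\in\mathbb G$ there is a permutation matrix $\Pi$ such that $g\Pi=Ke^SU$, with $K$ orthogonal, $U$ upper triangular with unit diagonal, $|S-\kappa(g)|\le C_0$ and $\|U\|\le C_0$.
\end{lemma}

\begin{proof}
Call a matrix bounded if it and its inverse have norm at most a constant depending only on $d$. Write $g=K'e^\kappa K''$ with $\kappa=\kappa(g)$ and $K',K''$ orthogonal. For some $\Pi$, all leading principal minors of $K''\Pi$ are nonzero. By compactness of $\mathrm O(d)$, we may choose $\Pi$ so that they are bounded away from zero. Then $K''\Pi=LT$, with $L$ lower triangular, $T$ upper triangular, and both bounded.

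As $\kappa\in\mathfrak a^+$, the matrix $K'e^\kappa Le^{-\kappa}$ is bounded. It thus equals $KT'$, with $K$ orthogonal and $T'$ bounded and upper triangular. Hence $g\Pi=Ke^\kappa(e^{-\kappa}T'e^\kappa)T$, and the last two factors are bounded and upper triangular. It remains to change the signs of some columns of $K$.
\end{proof}

\begin{lemma}\label{lem:wall}
For all $\xi$, $i<d$, $j\le n$ and $x\ge1$,
\[
\Q_\xi\big(\|U_n\|\le C_0,\ \alpha_i\cdot S_j<-x\big)\le Ce^{-cx}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:U}, on this event the entry $(T_j)_{i,i+1}$ lies in an interval of length $2C_0e^{-x}(T_j)_{i+1,i+1}$. The interval is determined by the diagonal of $T_j$ and by the matrices $T_l$, $l\neq j$.

By \ref{A2} and the Jacobian of the factorization $g=KT$, the conditional law of $(K_j,T_j)$ given the past is at most $C\,dK\otimes\nu(dT)$. Here $dK$ is Haar measure on $\mathrm O(d)$ and
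\[
\nu(dT)=f_0(T)\prod_{l=1}^dT_{ll}^{\theta_l+d-l}\,dT .
\]
The law of $(T_l)_{l>j}$ depends on the first $j$ steps only through $K_j$. By Fubini's theorem, it is therefore enough to bound the $\nu$-measure of a set on which $T_{i,i+1}$ lies in such an interval, determined by the diagonal of $T$.

As in \eqref{eq:moments}, $\nu(|\kappa(T)|>y)\le Ce^{-cy}$. On $\{|\kappa(T)|\le y\}$, both the entries of $T$ and the density of $\nu$ are at most $Ce^{Cy}$. The measure is thus at most $Ce^{-cy}+Ce^{Cy-x}$, and we take for $y$ a small multiple of $x$.
\end{proof}

\begin{lemma}\label{lem:good}
On the event $E_n(a)$ of Theorem \ref{thm:cone}, we have $|w\cdot\kappa(G_n)-\gamma n-a/\beta|\le C'$, where $C'$ does not depend on $n$ or $a$.
\end{lemma}

\begin{proof}
We have $\alpha_i\cdot S_j\ge\delta\sqrt{j^*}-C'$ for all $i$ and $j$. For $i\in J'$ this is part of \eqref{eq:E1}. For $i\notin J'$ it follows from $|Y_j|\le C\sqrt j$ and \eqref{eq:drift}. Consequently
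\[
\sum_{j\le n}\big\|e^{-S_j}A_je^{S_j}-\mathrm{Id}\big\|\le C'\sum_{j\le n}\exp\big(2C(1+j^*)^{1/4}-\delta\sqrt{j^*}\big)\le C''.
\]
By \eqref{eq:U}, $U_n$ is bounded, and so is its inverse, because $U_n$ is unipotent. By \eqref{eq:lip}, $\kappa(G_n)$ is within a bounded distance of the decreasing rearrangement of $S_n$. Since $\alpha_i\cdot S_n\ge-C'$ for all $i$, it is within a bounded distance of $S_n$. We conclude by \eqref{eq:V} and \eqref{eq:E2}.
\end{proof}

\subsection{Brownian motion in an orthant}\label{sec:BM}
Consider a nondegenerate centred Brownian motion in $\R^q$. Let $\zeta$ be its exit time from the open positive orthant, and let $k_s(x,y)=k_s(y,x)$ be the transition density of the killed process. A linear map turns the process into a standard Brownian motion, and the orthant into a convex cone. The exit exponent $p$ is the degree of the positive harmonic function of this cone which vanishes on the boundary. For $q\ge2$ it is the positive solution of $p(p+q-2)=\lambda_*$, where $\lambda_*$ is the principal Dirichlet eigenvalue of the trace of the cone on the unit sphere.

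We use two consequences of the heat kernel expansion in \cite{BS97}; see also \cite{DW15}. First,
\begin{equation}\label{eq:BM1}
\P_x(\zeta>s)\le C\big(|x|/\sqrt s\big)^p\qquad\text{for all $x$ and $s>0$}.
\end{equation}
Second, for each compact subset $\mathcal K$ of the open orthant there is $c>0$ such that
\begin{equation}\label{eq:BM2}
k_s(x,y)\ge c\,s^{-(p+q)/2},\qquad s\ge1,\quad x\in\mathcal K,\quad y\in\sqrt s\,\mathcal K.
\end{equation}
The exit times from the open and the closed orthant are almost surely equal.

\section{Proof of the cone estimates}\label{sec:cone}

In this section $p=p(J)$, $p'=p(J')$ and $q=|J|+1$, so that $\chi=p'/2+(p+q)/2$. The first term is the cost of leaving the tip of the cone, and the second is the cost of returning. We cut time into blocks whose lengths grow geometrically with a large integer ratio $R$. Each block loses a constant factor that does not depend on $R$, and this changes the exponent only by $O(1/\log R)$. All estimates are uniform in the initial flag, which we omit. We may assume that $\ee<1$.

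\begin{lemma}\label{lem:start}
For some $C$, and all $x$ and $n\ge1$,
\[
\Q(x+Z_j\ge0\text{ for all }j\le n)\le C(1+|x|)^Cn^{-p'/2+\ee}.
\]
\end{lemma}

\begin{proof}
Fix $A>p'$ and let $W_t(x)=(1+|x|/\sqrt t)^A$. We claim that, for $R$ large and all integers $t\ge t_0(R)$,
\begin{equation}\label{eq:step1}
\E_\Q\big[W_{Rt}(x+Z_{(R-1)t});\ x+Z_j\ge0\text{ for }j\le(R-1)t\big]\le R^{-p'/2+\ee}\,W_t(x).
\end{equation}
The constants in the proof of the claim do not depend on $R$.

If $|x|\ge\sqrt{Rt}$, then by \eqref{eq:moments} the left side is at most $C(|x|/\sqrt{Rt})^A\le CR^{-A/2}W_t(x)$.

Let $|x|\le\sqrt{Rt}$. By Lemma \ref{lem:FCLT}, \eqref{eq:BM1} and compactness, for $t\ge t_0(R)$ the event in \eqref{eq:step1} has probability at most $C(1+|x|/\sqrt t)^{p'}R^{-p'/2}$. By \eqref{eq:moments}, the weight has all its moments bounded. H\"older's inequality with a large exponent then bounds the left side by $CR^{-p'/2+\ee/2}W_t(x)$. This proves the claim.

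Apply \eqref{eq:step1} with $t=t_0,Rt_0,\dots,R^{L-1}t_0$ and use the Markov property. Since $W_t\ge1$, the probability of staying in the orthant up to time $t_0(R^L-1)$ is at most $R^{-L(p'/2-\ee)}W_{t_0}(x)$. Take the largest $L$ for which this time is at most $n$.
\end{proof}

\begin{lemma}\label{lem:end}
For some $C$, and all $x\in\R^q$, $b\ge1$ and $n\ge1$,
\[
\Q\big(x+Z^\circ_j\ge0\text{ for all }j\le n,\ |x+Z^\circ_n|\le b\big)\le Cb^Cn^{-(p+q)/2+\ee}.
\]
\end{lemma}

\begin{proof}
Fix $A>p+q$ and let $\widetilde W_t(x)=(1+|x|/\sqrt t)^{-A}$. We claim that, for $R$ large and $t\ge t_0(R)$,
\begin{equation}\label{eq:step2}
\E_\Q\big[\widetilde W_{t}(x+Z^\circ_{(R-1)t});\ x+Z^\circ_j\ge0\text{ for }j\le(R-1)t\big]\le R^{-(p+q)/2+\ee}\,\widetilde W_{Rt}(x).
\end{equation}
Again the constants below do not depend on $R$. Put $y=x/\sqrt{Rt}$, so that $\widetilde W_{Rt}(x)=(1+|y|)^{-A}$.

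If $|y|>R$, we distinguish whether or not $|Z^\circ_{(R-1)t}|>|x|/2$. By \eqref{eq:moments}, the left side is at most
\[
C|y|^{-2A}+C(\sqrt R\,|y|)^{-A}\le CR^{-A/2}(1+|y|)^{-A}.
\]

For $|y|\le R$, by Lemma \ref{lem:FCLT} and compactness, it suffices to prove that, with $s=1-1/R$ and $k_s$ the killed kernel of $B^J$,
\begin{equation}\label{eq:int}
\int k_s(y,z)\,(1+\sqrt R\,|z|)^{-A}\,dz\le CR^{-(p+q-\ee)/2}(1+|y|)^{-A}.
\end{equation}
We have $k_s(y,z)\le Ce^{-c|y-z|^2}$. So the region $|z|>1$ contributes at most $CR^{-A/2}(1+|y|)^{-A}$. By the Chapman--Kolmogorov equation, symmetry and \eqref{eq:BM1}, we also have $k_s(y,z)\le C\,\P_z(\zeta>s/2)\le C|z|^p$. A weighted geometric mean of the two bounds gives
\[
k_s(y,z)\le C|z|^{p-\ee}(1+|y|)^{-A},\qquad |z|\le1.
\]
Integration and scaling yield \eqref{eq:int}, and hence the claim.

Let $L$ be the largest integer with $t_0(R^L-1)\le n$. On the last $t_0(R^L-1)$ steps, apply \eqref{eq:step2} with $t=R^{L-1}t_0,\dots,Rt_0,t_0$. Since $\widetilde W_t\le1$ everywhere, and $\widetilde W_{t_0}(z)\ge(1+b)^{-A}$ for $|z|\le b$, the probability is at most $(1+b)^AR^{-L((p+q)/2-\ee)}$.
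\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
For (i), start the walk from $x\one$. Apply Lemma \ref{lem:start} up to time $\lfloor n/2\rfloor$ and Lemma \ref{lem:end} afterwards, both with $\ee/2$.

For (ii), let $D=(1,2)^{|J'|+1}$ and $D^\circ=(1,2)^q$. For $z$ in the closure of $D$, respectively of $D^\circ$, consider the events
\begin{gather*}
\big\{z+B^{J'}_s>0\text{ for }s\le R-1,\quad z+B^{J'}_{R-1}\in\sqrt R\,D\big\},\\
\big\{\sqrt R\,z+B^{J}_s>0\text{ for }s\le R-1,\quad \sqrt R\,z+B^{J}_{R-1}\in D^\circ\big\}.
\end{gather*}
By \eqref{eq:BM2} and the symmetry of the kernel, their probabilities are at least $3c_0R^{-p'/2}$ and $3c_0R^{-(p+q)/2}$, where $c_0>0$ does not depend on $R\ge2$. Fix $R$ with $c_0^2\ge R^{-\ee/2}$. From now on the constants may depend on $R$.

Replace ``$>0$'' by ``$>\delta_1$'' and add the requirement $\sup_{s\le R-1}|B_s|<C_1$. The resulting events are open, and their probabilities are lower semicontinuous in $z$. By compactness we can choose $\delta_1\in(0,1/2)$ and $C_1$ so that the bounds hold with $2c_0$. By Lemma \ref{lem:FCLT}, there is $t_0$ such that for $t\ge t_0$ they hold with $c_0$ for the process $Y_{\lfloor ts\rfloor}/\sqrt t$, uniformly in $z$. By \eqref{eq:moments}, we may require in addition that the $(R-1)t$ matrices involved satisfy $|\kappa(g)|\le t^{1/4}$. We call these two events the outward and the inward event at scale $t$.

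Let $t_l=t_0R^l$, and let $L$ be the largest integer with $t_L\le n/16$. We impose the following requirements, one after the other.
\begin{enumerate}[label=(\alph*)]
\item The first $t_0$ matrices satisfy $|\kappa(g)|\le C$, and $Z_{t_0}\in\sqrt{t_0}\,D$.
\item For $0\le l<L$, the outward event at scale $t_l$ occurs between times $t_l$ and $t_{l+1}$, with $z=Z_{t_l}/\sqrt{t_l}$.
\item Between times $t_L$ and $n-t_L$, we have $Z_j>\delta_1\sqrt{t_L}$, $|Y_j-Y_{t_L}|<C\sqrt n$ and $|\kappa(g_j)|\le t_L^{1/4}$. At time $n-t_L$, the vector $Z^\circ-ae_1$ is in $\sqrt{t_L}\,D^\circ$, and the coordinates of $Z$ indexed by $J'\setminus J$ exceed $C_2\sqrt{t_L}$.
\item For $L>l\ge0$, the inward event at scale $t_l$ occurs between times $n-t_{l+1}$ and $n-t_l$, with $z=(Z^\circ_{n-t_{l+1}}-ae_1)/\sqrt{t_{l+1}}$.
\item The last $t_0$ matrices satisfy $|\kappa(g)|\le C$.
\end{enumerate}
During (d), $Y$ moves by at most $C_1\sum_{l<L}\sqrt{t_l}\le 3C_1\sqrt{t_L}$. We choose $C_2$ so large that the coordinates indexed by $J'\setminus J$ stay above $\sqrt{t_L}$ there.

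For $t_0$ and $C$ large, each of (a), (c) and (e) has conditional probability at least some $c>0$, by Lemma \ref{lem:FCLT}. For (c) we use that $n/t_L$ stays in $[16,16R]$, that $a/\sqrt{t_L}\to0$, and that $B^{J'}$ has full support in path space. The total probability is therefore at least
\[
c^3\big(c_0^2R^{-\chi}\big)^L\ge c^3n^{-\chi-\ee/2}.
\]

In a block of scale $t_l$, the number $j^*$ lies between $t_l$ and $Rt_l$. In (c) it lies between $t_L$ and $8Rt_L$. The times $j\ge n/8$ belong to (c), (d) or (e), and $0\le a\le n^{1/4}$. Hence (a)--(e) imply \eqref{eq:E1} and \eqref{eq:E2}, for suitable $\delta$ and $C$ and all large $n$.
\end{proof}

\section{Proof of the asymptotics of the extremal position}\label{sec:proof}

\subsection{The first moment}
For every initial flag, $\sum_{|u|=n}e^{-V(u)}h_\theta(G_u\xi)$ is a nonnegative martingale, by \ref{A4}. It is therefore almost surely bounded, and $\inf_uV(u)>-\infty$. Let $\mathscr B_y$ be the event that $V(u)\ge-y$ for all $u$, for each of the $d!$ permutation matrices taken as $K_0$. Then $\P(\mathscr B_y)\to1$ as $y\to\infty$.

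\begin{proposition}\label{prop:first}
Let $\ee,y>0$. For all large $n$, all $0\le a\le2\chi\log n$ and all $b\ge0$,
\[
\P\Big(\mathscr B_y,\ \exists\,|u|=n:\ w\cdot\kappa(G_u)\le\gamma n+\frac a\beta,\ \sum_{i\in J}t_i\,\alpha_i\cdot\kappa(G_u)\ge b\Big)\le e^{a-b}\,n^{-\chi+2\ee}.
\]
\end{proposition}

\begin{proof}
Let $u$ be such a particle, and take for $K_0$ the permutation matrix that Lemma \ref{lem:pivot} gives for $G_u$. Then $\|U(u)\|\le C_0$ and $\alpha_i\cdot S(u)\ge-2C_0$ for all $i$. By \eqref{eq:V},
\[
V(u)+\sum_{i\in J}t_i\,\alpha_i\cdot S(u)\le a+C,\qquad V(u)\le a-b+C .
\]
Since $V(u)\ge-y$ and $t_i>0$ for $i\in J$, the first inequality gives $|Z^\circ(u)|\le x:=(\log n)^2$ for large $n$. By \eqref{eq:m21}, the probability is at most
\[
Ce^{a-b}\sup_\xi\Q_\xi\big(V_j\ge-y\text{ for all }j\le n,\ \|U_n\|\le C_0,\ |Z^\circ_n|\le x\big).
\]
By Lemma \ref{lem:wall}, the part of this event on which $\alpha_i\cdot S_j<-x$ for some $i$ and $j$ has probability at most $Cne^{-cx}$. On the remaining part, $Z_j\ge-x$ for all $j\le n$, and Theorem \ref{thm:cone}(i) applies.
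\end{proof}

\subsection{The second moment}

\begin{proposition}\label{prop:second}
Let $\ee>0$. There is $C$ such that the following holds for all large $n$. If $\mathcal T$ is a nonempty set of integers in $[n,2n]$ and $a=\chi\log n-\log|\mathcal T|$, then
\[
\P\big(M_l\le\gamma l+a/\beta+C\text{ for some }l\in\mathcal T\big)\ge n^{-6\ee}.
\]
\end{proposition}

\begin{proof}
Note that $0\le a\le\chi\log n$, because $\chi>1$. Fix an initial flag. Call a particle $u$ \emph{counted} if $l=|u|\in\mathcal T$ and its line of descent satisfies $E_l(a)$. Let $X$ be the number of counted particles. By Lemma \ref{lem:good}, it suffices to bound $\P(X>0)$ from below. By \eqref{eq:m21} and Theorem \ref{thm:cone}(ii),
\begin{equation}\label{eq:EX}
\E X\ge c\,|\mathcal T|\,e^an^{-\chi-\ee}=c\,n^{-\ee}.
\end{equation}

We sort the pairs of counted particles by their last common ancestor $u$. Let $H(u)$ be a function of the line of descent of $u$ with two properties. First, $H(u)\ge1$ if $u$ is counted. Second, whatever the matrix of a child of $u$, the conditional mean of the number of counted particles in the subtree of that child is at most $H(u)$. The subtrees of distinct children are conditionally independent. Hence, by \ref{A1} and \eqref{eq:m21},
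\begin{equation}\label{eq:EX2}
\E X^2\le\E(1+N)^2\;\E\sum_uH(u)^2\le C\sum_{j=0}^{2n}\E_\Q\big[e^{V_j}H_j^2\big],
\end{equation}
where $H_j$ is $H$ evaluated at $(g_1,\dots,g_j)$. We construct $H_j$ in two ranges.

\textit{The range $j\le n/4$.} By \eqref{eq:E1}, a child $u'$ of $u$ can have counted descendants only if
\[
V(u)\ge\delta\sqrt j-C,\qquad |V(u')-V(u)|\le C(1+j)^{1/4},\qquad |Z(u')|\le C\sqrt{j+1}.
\]
Seen from $u'$, the path of a counted descendant lasts at least $n/2$ steps. It satisfies the event of Theorem \ref{thm:cone}(i) with $x=C(j+\log n)$, and its final value of $V$ is at most $a+C-V(u')$. Since $|\mathcal T|e^an^{-\chi}=1$, formula \eqref{eq:m21} shows that we may take
\[
H_j=Cn^{\ee}(j+\log n)^C\,e^{-V_j+C(1+j)^{1/4}}\,1_{\{V_j\ge\delta\sqrt j-C\}} .
\]
These $j$ contribute to \eqref{eq:EX2} at most
\[
Cn^{2\ee}\sum_{j\ge0}(j+\log n)^Ce^{-\delta\sqrt j+C(1+j)^{1/4}}\le Cn^{2\ee}(\log n)^C .
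\]

\textit{The range $j>n/4$.} For $l\in\mathcal T$ with $l\ge j$, we have $j\ge l/8$. By \eqref{eq:E1} and \eqref{eq:E2}, the event $E_l(a)$ is therefore contained in
\[
F_{j,l}=\big\{Z_i\ge-C\text{ for }i\le j,\quad V_j-a\ge\delta\sqrt{l-j}-C,\quad |Z^\circ_j|\le a+C(1+l-j)^2\big\}.
\]
If $l>j$, it also forces $|V_{j+1}-V_j|\le C(1+l-j)^{1/4}$. Since $V_l\le a+C$ on $E_l(a)$, formula \eqref{eq:m21} shows that we may take
\[
H_j=C\sum_{l\in\mathcal T,\ l\ge j}e^{a-V_j+C(1+l-j)^{1/4}}\,1_{F_{j,l}} .
\]
On $F_{j,l}\cap F_{j,l'}$ we have $V_j-a\ge\frac\delta2\big(\sqrt{l-j}+\sqrt{l'-j}\big)-C$. By Theorem \ref{thm:cone}(i),
\[
\Q(F_{j,l})\le C(\log n+l-j)^Cn^{-\chi+\ee}.
\]
Expanding the square, we see that these $j$ contribute at most
\[
Ce^an^{-\chi+\ee}\sum_{l\in\mathcal T}\sum_{j\le l}\sum_{l'\ge j}(\log n+l-j)^C\,e^{-c\sqrt{l-j}-c\sqrt{l'-j}}\le Cn^{\ee}(\log n)^C .
\]

Thus $\E X^2\le n^{3\ee}$ for large $n$. We conclude by \eqref{eq:EX} and the inequality $\P(X>0)\ge(\E X)^2/\E X^2$.
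\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Lower bounds.} Apply Proposition \ref{prop:first} with $b=0$ and $a=(\chi-3\ee)\log n$, and let $y\to\infty$. This gives
\[
\P\big(M_n\le\gamma n+(\chi-3\ee)\beta^{-1}\log n\big)\to0 .
\]
With $a=(\chi-1-3\ee)\log n$, the bounds of the proposition are summable in $n$. By the Borel--Cantelli lemma, $\liminf(M_n-\gamma n)/\log n\ge(\chi-1)/\beta$ almost surely.

\textit{Upper bounds.} For $A$ large, the steps with $|\kappa(g)|\le A$ form a supercritical Galton--Watson process with finite variance. On survival, some particle almost surely starts an infinite process of this kind. Hence there is a constant $r>1$ such that, $\mathbf P$-almost surely for all large $j$, generation $j$ contains at least $r^j$ particles $u$ with $|\kappa(G_u)|\le2Aj$.

Let $\eta>0$, $\ee=(\eta\log r)/7$, $j=\lfloor\eta\log n\rfloor$ and $n'=n-j$. Apply Proposition \ref{prop:second}, with $n'$ in place of $n$, to the independent subtrees of these particles. If there are at least $r^j$ of them, the conditional probability that its event fails in all these subtrees is at most
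\[
(1-n^{-6\ee})^{r^j}\le\exp(-n^\ee/r),
\]
which is summable in $n$. So $\mathbf P$-almost surely, for all large $n$, the event occurs in one of them. By \eqref{eq:lip}, the first $j$ steps change $w\cdot\kappa$ by at most $C'\eta\log n$, where $C'$ does not depend on $\eta$. Taking $\mathcal T=\{n'\}$, and increasing $C'$, we get
\[
M_n\le\gamma n+(\chi/\beta+C'\eta)\log n\qquad\text{for all large }n .
\]
Taking for $\mathcal T$ all the integers in $[n',2n']$, we get
\[
M_l\le\gamma l+\big((\chi-1)/\beta+C'\eta\big)\log l\qquad\text{for infinitely many }l .
\]
Letting $\eta\to0$ proves the convergence in probability and the value of the lower limit. It also shows that the upper limit is at most $\chi/\beta$. Equality holds because a subsequence converges almost surely to $\chi/\beta$.

\textit{The minimizing particle.} Let $i\in J$ and $\eta>0$. Apply Proposition \ref{prop:first} with $a=(\chi+\ee)\log n$ and $b=t_i\eta\log n$, where $3\ee<\min\{t_i\eta,1\}$. Since $\mathbf P(M_n\le\gamma n+a/\beta)\to1$, it follows that $\mathbf P(\alpha_i\cdot\kappa(G_{u_n})\ge\eta\log n)\to0$.
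\end{proof}

\appendix
\section{List of symbols}

\begin{itemize}[leftmargin=3cm]
\item[$\kappa(g)$] logarithms of the singular values of $g$
\item[$\sigma(g,\xi)$] logarithms of the diagonal entries of the triangular factor
\item[$\alpha_i,\ \rho$] $e_i-e_{i+1}$, and the vector with entries $(d+1)/2-i$
\item[$\Lambda$] logarithm of the dominant eigenvalue of $P_\theta$
\item[$\beta,\ \theta,\ t_i$] critical parameter and tilt, see \eqref{eq:theta} and \ref{A4}
\item[$J,\ J'$] gaps pinned at time $n$, and gaps without drift
\item[$v,\ \Sigma,\ \gamma$] drift and covariance under $\Q_\xi$, and the speed $w\cdot v$
\item[$Y_n,\ V_n$] $S_n-nv$ and $-\theta\cdot Y_n$
\item[$Z_n,\ Z_n^\circ$] $V_n$ together with the gaps indexed by $J'$, respectively by $J$
\item[$p(I),\ \chi$] exit exponents, and the coefficient \eqref{eq:chi}
\end{itemize}

\end{document}
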